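\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Gb}{\overline G}
\newcommand{\Hb}{\overline H}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Subconvexity for $GL(3)\times GL(2)$ twists]{SUBCONVEXITY FOR $GL(3)\times GL(2)$ TWISTS\\ WITHOUT THE DELTA METHOD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed Hecke cusp forms $\pi$ on $SL(3,\Z)$ and $f$ on $SL(2,\Z)$, and a non-trivial character $\chi$ of prime modulus $p$, Sharma proved that
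\[
L\left(\tfrac12,\pi\times f\times\chi\right)\ll_{\pi,f,\epsilon}p^{\frac32-\frac1{16}+\epsilon}.
\]
We give a short proof. It consists of one amplified application of Cauchy's inequality to the Rankin--Selberg integral, followed by Weil's bound for character sums in one variable. Combined with a known bound for Hecke operators, the same proof replaces $1/16$ by $1/12$.
\end{abstract}
\maketitle

\section{Introduction}

Fix a Hecke--Maass cusp form $\pi$ for $SL(3,\Z)$ and a Hecke cusp form $f$ for $SL(2,\Z)$, either holomorphic or Maass. For a prime $p$ and a non-trivial Dirichlet character $\chi$ modulo $p$, put
\begin{equation}\label{series}
L(s,\pi\times f\times\chi)=\sum_{r,n\ge1}\frac{\lambda_\pi(r,n)\lambda_f(n)\chi(nr^2)}{(nr^2)^s},\qquad \Re s>1.
\end{equation}
This $L$-function is entire and has conductor $p^6$, so convexity bounds its central value by $p^{3/2+\epsilon}$. Our aim is a simple proof of the following theorem of Sharma \cite{Sharma}.

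\begin{theorem}\label{main}
For all $\pi$, $f$, $p$ and $\chi$ as above,
\[
L\left(\tfrac12,\pi\times f\times\chi\right)\ll_{\pi,f,\epsilon}p^{\frac32-\frac1{16}+\epsilon}.
\]
\end{theorem}

In the last step of the proof the norm of a Hecke operator is estimated trivially. Using its spectral gap instead gives an exponent which, to our knowledge, is new in this generality.

\begin{theorem}\label{better}
Under the same hypotheses,
\[
L\left(\tfrac12,\pi\times f\times\chi\right)\ll_{\pi,f,\epsilon}p^{\frac32-\frac1{12}+\epsilon}.
\]
\end{theorem}

Sharma also obtains a bound for $L(1/2,\pi\otimes\chi)$ by letting $f$ be an Eisenstein series. We use the boundedness of $f$, and do not treat that variant.

The first result on this problem is due to Blomer \cite{Blomer}, who obtained the exponent $5/4$ for self-dual $\pi$ and quadratic $\chi$. Munshi treated general $\pi$, first for twists on $GL(3)$ \cite{Munshi4} and then for $GL(3)\times GL(2)$ in the $t$-aspect \cite{Munshi32}. The first of these arguments was greatly shortened by Holowinsky and Nelson \cite{HolNel}; see \cite{Schumacher} for a version in terms of zeta integrals. The second is the model for Sharma's proof, which was extended to trace functions by Lin, Michel and Sawin \cite{LMS} and to the hybrid aspect by Huang and Xu \cite{HuangXu}. These proofs of Theorem \ref{main} follow one plan. They use the delta method with conductor lowering, the Voronoi formulae on $GL(3)$ and $GL(2)$, Cauchy's inequality, Poisson summation and an analysis of oscillatory integrals. They end with a character sum in several variables, which requires Deligne's theorem.

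Of these steps we keep only Cauchy's inequality. We write the $L$-value exactly as the integral of the inner product of two vector-valued forms, whose values are functions on the flags in $\F_p^3$. After amplification, all that is needed is a bound for certain matrix coefficients of $PGL(3,\F_p)$, and this follows from Weil's estimate. There are no auxiliary moduli, and the variable $r$ in \eqref{series} never appears.

Amplification goes back to Duke, Friedlander and Iwaniec \cite{DFI}. Its use on periods for $GL(n+1)\times GL(n)$ and for unitary groups is due to Marshall \cite{Marshall} and Nelson \cite{Nelson1,Nelson2}; see also Yang \cite{Yang}. From \cite{Marshall,Nelson1} we borrow the use of a test function supported near the identity, and from \cite{Nelson1} the idea of getting the saving from the centre of the smaller group. The closest work is that of Hu and Nelson \cite{HuNel1,HuNel2}, who treat square conductors. They remark in \cite{HuNel1} that without this restriction one would probably need character sums in place of their volume bound. Theorem \ref{finite} below supplies such an estimate for $GL(3)\times GL(2)$. For $GL(2)\times GL(1)$ the analogous sums occur in the work of Bykovskii \cite{Byk} and of Fouvry, Kowalski and Michel \cite{FKM}.

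\section{The set up}

\begin{remark}[Notation]
Implied constants may depend on $\pi$, $f$ and $\epsilon$, and $\epsilon$ may change from line to line. We may assume that $p$ is large. The parameter $L$ satisfies $p^{1/8}\le L\le p^{1/6}$, and $\ell,\ell'$ denote primes in $[L,2L]$. Inner products are linear in the first variable.
\end{remark}

\subsection{The groups}
Let $G=PGL(3)$, and embed $H=GL(2)$ in $G$ by $h\mapsto\diag(h,1)$. Put $\Gb=G(\F_p)$ and $\Hb=H(\F_p)$. Let $u_{ij}(x)$ be the elementary matrix with $x$ in position $(i,j)$, and let $N=\{u_{12}(x)\}\subset H$. We identify $G(\R)$ with $SL(3,\R)$ and $\Gamma=G(\Z)$ with $SL(3,\Z)$, and write $\Gamma_H=GL(2,\Z)$. At each prime $q$, Haar measures give volume $1$ to the groups of $\Z_q$-points.

The function
\[
t(g)=g_{33}\,(g^{-1})_{33}
\]
is well defined on $G$ and is invariant under $H$ on both sides. Fix a compact neighbourhood $\Omega$ of $1$ in $G(\R)$ such that $1/2\le t\le2$ on $\Omega\Omega^{-1}$.

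We represent the points of $\Gamma_H\backslash H(\R)$ by the matrices
\[
h=D^{1/2}\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}\vartheta ,
\]
where $D>0$, $x+iy$ lies in the usual fundamental domain, and $\vartheta$ is a rotation by an angle in $[0,\pi)$. The measure is a constant multiple of $D^{-1}y^{-2}\,dD\,dx\,dy\,d\vartheta$. Let $X$ be the set of these $h$ with $1/L\le D\le L$, so that $\vol X\ll\log p$. Put
\[
w(h)=\min(1,p/y).
\]
In $SL(3,\R)$ the element $h$ is the product of
\[
\diag(a_1(h),a_2(h),a_3(h))=\diag(D^{1/6}y^{1/2},\,D^{1/6}y^{-1/2},\,D^{-1/3})
\]
and a bounded matrix. Hence, for a real matrix $\delta$ with $\det\delta\asymp1$,
\begin{equation}\label{entries}
h'^{-1}\delta h\in\Omega\Omega^{-1}\quad\Longrightarrow\quad\delta_{ij}\ll a_i(h')/a_j(h).
\end{equation}

\subsection{Standard facts}
We regard $\pi$ and $f$ as cuspidal representations of $G(\A)$ and $H(\A)$. Let $\chi_\A$ be the idele class character attached to $\chi$. Its component at $p$ is $\bar\chi$ on $\Z_p^\times$ and is trivial on $p$. Let $\psi=\prod_{q\le\infty}\psi_q$ be the standard character of $\A/\Q$. Spherical Whittaker functions are normalised to be $1$ at the identity.

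\smallskip
(A) \emph{The Rankin--Selberg integral} \cite{JPSS,Cogdell}. Let $\varphi\in\pi$ and $\Psi\in f\otimes\chi_\A$ have Whittaker functions $\prod W_q$ and $\prod W'_q$ with respect to $\psi$ and $\bar\psi$. For $\Re s$ large,
\begin{equation}\label{RS}
\int_{H(\Q)\backslash H(\A)}\varphi\Psi\,|\det|^{s-1/2}=\prod_{q\le\infty}\int_{N(\Q_q)\backslash H(\Q_q)}W_qW'_q\,|\det|^{s-1/2}.
\end{equation}
The left side converges absolutely for all $s$. If $q\ne p$ is finite and $W_q,W'_q$ are spherical, the local integral is the Euler factor of \eqref{series} at $q$. Let $L_\infty(s)$ be the gamma factor, which depends only on $\pi$, $f$ and $\chi(-1)$. Then
\[
\Lambda(s)=p^{3(s-1/2)}L_\infty(s)L(s,\pi\times f\times\chi)
\]
is entire, and $|\Lambda(s)|=|\Lambda(1-\bar s)|$.

\smallskip
(B) \emph{The real place.} There are Whittaker functions $W_\infty,W'_\infty$, finite under the maximal compact subgroups, whose local integral is $L_\infty(s)$ \cite{HIM}. By \cite[Theorem 1]{HC} there is $\alpha\in C_c^\infty(G(\R))$, supported in $\Omega$, such that $W_\infty(g')=\int\alpha(g)W_\infty(g'g)\,dg$. We fix these data once for each sign $\chi(-1)$.

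\smallskip
(C) \emph{The place $p$.} Being generic and unramified, $\pi_p$ is a full unramified principal series. By \cite{Bernstein},
\[
\langle v,v'\rangle=\int_{N(\Q_p)\backslash H(\Q_p)}v(h)\overline{v'(h)}\,dh
\]
is a $G(\Q_p)$-invariant inner product on its Whittaker model.

\smallskip
(D) \emph{Hecke eigenvalues.} We have
\[
L^{1-\epsilon}\ll\sum_\ell|\lambda_\pi(1,\ell)|^2\ll L,\qquad\sum_\ell|\lambda_f(\ell)|^2\ll L.
\]
The upper bounds are the Rankin--Selberg estimates. The lower bound is the prime number theorem for $\pi\times\tilde\pi$ \cite[Lemma 5.1]{LWY}, with higher prime powers removed by \cite[Proposition 2.4]{RS}.

\section{Sketch of the proof}

This section is only a guide, and ignores factors $p^\epsilon$. Let $V$ be the space of functions on the flags in $\F_p^3$, so that $\dim V\asymp p^3$. From $\pi$ we build a $V$-valued form $\Phi$ on $G(\R)$ with $\|\Phi\|^2\ll p^3$. From $f$ and $\chi$ we build a bounded $V$-valued form $\xi$ on $H(\R)$. They satisfy
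\[
\Lambda(1/2)=\int_X\langle\xi(h),\Phi(h)\rangle\,dh+O(p^{3/2}L^{-1/2}).
\]
The integral is the inner product of $\Phi$ with a Poincar\'e series $P$. Since $\Phi$ is a Hecke eigenform, its square is bounded by $p^3$ times an average of $\langle T_\ell P,T_{\ell'}P\rangle$.

Each of these inner products is a sum over rational matrices $\delta$ of integrals of $\langle\delta\xi(h),\xi(h')\rangle$. The $\delta$ in $H(\Q)$ form Hecke operators for $f$, and contribute $1/L$ on average. For every other $\delta$ the integrand is $O(p^{-1/2})$, and a crude count gives a total of $p^{-1/2}L^3$. The choice $L=p^{1/8}$ gives Theorem \ref{main}.

\section{The integral representation}

\subsection{The $GL(3)$ vector}
Let $V$ be the subspace of the Whittaker model of $\pi_p$ fixed by the kernel of $G(\Z_p)\to\Gb$. By (C) and the Iwasawa decomposition, $V$ is a unitary representation of $\Gb$ isomorphic to the permutation representation on the flags in $\F_p^3$.

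For $v\in V$, let $\varphi_v\in\pi$ be the form whose Whittaker function is $W_\infty$ at infinity, $v$ at $p$, and spherical elsewhere. The ratio $\|\varphi_v\|_{L^2}/\|v\|$ does not depend on $v$, because $\pi_p$ is irreducible. If $v$ is spherical, then $\|v\|\ge1$ and $\varphi_v$ does not depend on $p$. So the ratio is $O(1)$. Define $\Phi:G(\A)\to V$ by
\[
\varphi_v(g)=\langle v,\Phi(g)\rangle .
\]
Then $\|\Phi(g)\|^2$ is the sum of $|\varphi_v(g)|^2$ over an orthonormal basis of $V$. It is right $G(\widehat\Z)$-invariant, and therefore
\begin{equation}\label{Phinorm}
\int_{\Gamma\backslash G(\R)}\|\Phi(g)\|^2\,dg\ll\dim V\ll p^3 .
\end{equation}

The upper unipotent subgroup of $\Gb$ has a free orbit on the flags. So there is a non-zero $b\in V$ with
\begin{equation}\label{bessel}
u_{12}(x)b=u_{23}(x)b=\psi_p(x/p)\,b,\qquad u_{13}(x)b=b\qquad(x\in\Z_p).
\end{equation}
This is Gelfand's Bessel vector \cite{Gelfand}, and the next lemma is the usual support computation for such vectors. Let $K$ be the kernel of $H(\Z_p)\to\Hb$, and let $\tau=\diag(p^{-2},p^{-1})\in H(\Q_p)$.

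\begin{lemma}\label{support}
The restriction of $b$ to $H(\Q_p)$ is supported on $N(\Q_p)\tau K$. This set has volume $1/|\Hb|$ in $N(\Q_p)\backslash H(\Q_p)$.
\end{lemma}

\begin{proof}
Suppose that $b(h)\ne0$. For $x,y\in\Z_p$ we have
\[
\psi_p(y/p)\,b(h)=b\big(h\,u_{13}(x)u_{23}(y)\big)=\psi_p(h_{21}x+h_{22}y)\,b(h).
\]
Thus $(ph_{21},ph_{22})\equiv(0,1)\bmod p$, and so $h\in N(\Q_p)\diag(a,p^{-1})K$ for some $a$. The same argument with $u_{12}(x)$ gives $\psi_p(x/p)=\psi_p(apx)$ for $x\in\Z_p$, that is, $a\in p^{-2}(1+p\Z_p)$. Finally, the volume is $\vol(K)/\vol(N(\Q_p)\cap\tau K\tau^{-1})$, and the last group is $N(\Z_p)$.
\end{proof}

Since $\|b\|\ne0$, we may scale $b$ so that $b(\tau)=|\Hb|$. The lemma then gives
\begin{equation}\label{orth}
\|b\|^2=|\Hb|,\qquad\langle kb,b\rangle=0\quad\text{for }k\in\Hb\setminus N(\F_p),
\end{equation}
because in the second case the supports in $H(\Q_p)$ are disjoint.

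\subsection{The $GL(2)$ vector}
Put $\Psi(h)=\chi_\A(\det h)\phi(h\tau^{-1})$. Here $\phi\in f$ has the spherical Whittaker function at every prime, and its real component is chosen so that $\Psi$ has real component $W'_\infty$. Thus $\phi$ is one of two fixed cusp forms. If $k\in H(\Z_p)$ is lower triangular modulo $p$, then $\tau k\tau^{-1}\in H(\Z_p)$, so
\begin{equation}\label{borel}
\Psi(hk)=\bar\chi(\det k)\Psi(h).
\end{equation}
In particular $\Psi$ is right $K$-invariant. We may therefore define $\xi:H(\A)\to V$ by
\[
\xi(h)=\frac1{|\Hb|}\sum_{k\in\Hb}\Psi(hk)\,kb .
\]
Let $\eta=\sum_k\bar\chi(\det k)kb$, summed over the lower triangular subgroup of $\Hb$. That subgroup acts on $\eta$ by $\chi\circ\det$. Let $S\subset V$ be the span of the $\Hb$-translates of $\eta$.

\begin{lemma}\label{xi}
The values of $\xi$ lie in $S$, and $\|\xi(h)\|\ll w(h)^3$ for $h\in\Gamma_H\backslash H(\R)$.
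\end{lemma}

\begin{proof}
The first claim follows from \eqref{borel}. By \eqref{bessel} and \eqref{orth},
\[
\|\xi(h)\|^2=\sum_{x\in\F_p}\psi_p(x/p)C(x),\qquad C(x)=\frac1{|\Hb|}\sum_{k\in\Hb}\Psi(hk\,u_{12}(x))\overline{\Psi(hk)}.
\]
Replacing $k$ by $k\diag(s,1)$ and using \eqref{borel}, we find that $C(sx)=C(x)$ for $s\ne0$. Hence
\[
\|\xi(h)\|^2=C(0)-C(1)\le2\max_k|\phi(hk\tau^{-1})|^2 .
\]
View $\phi$ as a function of lattices in $\R^2$. It is $O(y^{-3})$, where the height $y\ge\sqrt3/2$ of a lattice is its covolume divided by the squared length of a shortest vector. The lattice attached to $hk\tau^{-1}$ is homothetic to a sublattice of index $p$ in $\Z^2h$. Its height is therefore at least $1/p$ times that of $\Z^2h$, and the bound follows.
\end{proof}

Let $F$ be $\Phi$ or $\xi$. Then $F$ is left invariant under the rational points and right invariant under the $\Z_q$-points for $q\neq p$. For a $\Z_p$-point $k$ we have $F(gk)=k^{-1}F(g)$. Now let $\gamma$ be a rational point which is also a $\Z_p$-point, and let it act on $V$ through its reduction modulo $p$. For real $g$ we get
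\begin{equation}\label{classical}
\gamma^{-1}F(\gamma_\infty g)=F(g\gamma_0^{-1}),
\end{equation}
where $\gamma_\infty$ and $\gamma_0$ are the images of $\gamma$ at infinity and at the primes other than $p$.

After the next lemma we use $F$ only on the real points. By \eqref{classical}, $F(\gamma g)=\gamma F(g)$ for $\gamma$ in $\Gamma$ or $\Gamma_H$ respectively. Also, summing \eqref{classical} over the cosets in a double coset gives a spherical Hecke operator away from $p$, of which $F$ is an eigenfunction.

\subsection{The period}

\begin{lemma}\label{period}
Put $I=\int_X\langle\xi(h),\Phi(h)\rangle\,dh$. Then
\[
L\left(\tfrac12,\pi\times f\times\chi\right)\ll|I|+p^{3/2+\epsilon}L^{-1/2}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{RS} to $\varphi_b$ and $\Psi$. Since $W'_p(\tau)=1$, Lemma \ref{support} shows that the local integral at $p$ is $|\det\tau|_p^{s-1/2}=p^{3(s-1/2)}$. So the right side is $\Lambda(s)$. On the left, replace $h$ by $hk$ and average over $k\in H(\Z_p)$. This gives
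\begin{equation}\label{identity}
\Lambda(s)=\int_{\Gamma_H\backslash H(\R)}\langle\xi(h),\Phi(h)\rangle\,|\det h|^{s-1/2}\,dh=\int_0^\infty J(D)D^{s-1/2}\,\frac{dD}D
\end{equation}
for all $s$, where $J(D)$ is the integral over $x,y,\vartheta$.

We truncate as in \cite[\S5.1]{MV}. On the line $\Re s=1+\epsilon$, the absolute convergence of \eqref{series} and Stirling's formula give $\Lambda(s)\ll p^{3/2+3\epsilon}e^{-|\Im s|}$. By the functional equation the same holds on $\Re s=-\epsilon$. Mellin inversion on these two lines yields
\[
J(D)\ll p^{3/2+3\epsilon}\min(D,1/D)^{1/2}.
\]
Take $s=1/2$ in \eqref{identity} and use this bound for $D\notin[1/L,L]$.
\end{proof}

\section{Cauchy and unfolding}

\subsection{Cauchy's inequality}
Let $\mathcal H$ be the Hilbert space of functions $F:G(\R)\to V$ which satisfy $F(\gamma g)=\gamma F(g)$ for $\gamma\in\Gamma$ and are square integrable on $\Gamma\backslash G(\R)$. Define a Poincar\'e series $P$ and a scalar majorant $E$ by
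\begin{align*}
P&=\int_XP_h\,dh,&P_h(g)&=\sum_{\gamma\in\Gamma}\alpha(h^{-1}\gamma g)\,\gamma^{-1}\xi(h),\\
E&=\int_Xw(h)E_h\,dh,&E_h(g)&=\sum_{\gamma\in\Gamma}|\alpha(h^{-1}\gamma g)| .
\end{align*}

\begin{lemma}\label{majorant}
The integral defining $P$ converges absolutely in $\mathcal H$. On $\Gamma\backslash G(\R)$ we have $\|E\|_1\ll p^\epsilon$ and $\|E\|_2\ll p^\epsilon L^{1/2}$.
\end{lemma}

\begin{proof}
Unfolding gives $\|E_h\|_1=\|\alpha\|_1$, and hence the bound for $\|E\|_1$. By unfolding and \eqref{entries},
\[
\|E_h\|_2^2\ll\#\{\gamma\in\Gamma:h^{-1}\gamma h\in\Omega\Omega^{-1}\}\ll\prod_{i,j}\Big(1+\frac{a_i(h)}{a_j(h)}\Big)\ll\max_{i,j}\Big(\frac{a_i(h)}{a_j(h)}\Big)^2 .
\]
So $\|E_h\|_2\ll y+\sqrt{Ly}$ for $h\in X$, and
\[
\int_Xw(h)\|E_h\|_2\,dh\ll\log p\int_{1/2}^\infty\min\Big(1,\frac py\Big)\big(y+\sqrt{Ly}\big)\frac{dy}{y^2}\ll p^\epsilon L^{1/2}.
\]
This bounds $\|E\|_2$. It also proves the first claim, since $\|P_h\|\ll w(h)\|E_h\|_2$ by Lemma \ref{xi}.
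\end{proof}

By unfolding and (B),
\[
\langle P_h,\Phi\rangle=\int_{G(\R)}\alpha(g)\varphi_{\xi(h)}(hg)\,dg=\varphi_{\xi(h)}(h)=\langle\xi(h),\Phi(h)\rangle .
\]
Thus $I=\langle P,\Phi\rangle$. Let $M_\ell$ be the set of integral $3\times3$ matrices of determinant $\ell$. It is a union of $\ell^2+\ell+1$ cosets of $\Gamma$. Define the Hecke operator on $\mathcal H$ by
\[
T_\ell F(g)=\frac1\ell\sum_{\gamma\in\Gamma\backslash M_\ell}\gamma^{-1}F(\gamma g).
\]
We use the same symbol for the operator on scalar functions obtained by omitting $\gamma^{-1}$. The adjoint $T_\ell^*$ is given by the same formula with $M_\ell^{-1}$ in place of $M_\ell$. By \eqref{classical}, $T_\ell^*\Phi=\bar\lambda_\ell\Phi$ with $|\lambda_\ell|=|\lambda_\pi(1,\ell)|$. Therefore
\[
I\sum_\ell|\lambda_\ell|^2=\Big\langle\sum_\ell\bar\lambda_\ell T_\ell P,\ \Phi\Big\rangle .
\]
Cauchy's inequality, \eqref{Phinorm} and (D) now give
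\begin{equation}\label{cauchy}
|I|^2\ll\frac{p^{3+\epsilon}}{L^2}\sum_{\ell,\ell'}|\lambda_\ell\lambda_{\ell'}|\,\big|\langle T_\ell P,T_{\ell'}P\rangle\big| .
\end{equation}

\subsection{Unfolding}
We have $T_\ell P_h(g)=\ell^{-1}\sum_{\gamma\in M_\ell}\alpha(h^{-1}\gamma g)\gamma^{-1}\xi(h)$. Pair this with the corresponding sum over $\gamma'\in M_{\ell'}$, put $\delta=\gamma'\gamma^{-1}$, and unfold. The result is
\begin{equation}\label{unfold}
\langle T_\ell P,T_{\ell'}P\rangle=\frac1{\ell\ell'}\int_X\int_X\sum_\delta m(\delta)\,\kappa(h'^{-1}\delta h)\,\langle\delta\xi(h),\xi(h')\rangle\,dh'\,dh ,
\end{equation}
where $\delta$ runs over the rational matrices of determinant $\ell'/\ell$, and
\[
\kappa(g')=\int_{G(\R)}\alpha(g)\overline{\alpha(g'g)}\,dg,\qquad m(\delta)=\#\{\gamma\in M_\ell/\Gamma:\delta\gamma\in M_{\ell'}\}.
\]
The function $\kappa$ is supported in $\Omega\Omega^{-1}$. The number $m(\delta)$ counts the lattices of index $\ell$ in $\Z^3$ and of index $\ell'$ in $\delta^{-1}\Z^3$. If $\delta\notin\Gamma$, only $\Z^3\cap\delta^{-1}\Z^3$ can qualify. Hence
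\begin{equation}\label{mult}
m=\mathbf 1_{\Gamma\diag(\ell',1,1/\ell)\Gamma}+\mathbf 1_{\ell=\ell'}\,(\ell^2+\ell+1)\,\mathbf 1_\Gamma .
\end{equation}
Write \eqref{unfold} as $\mathcal D(\ell,\ell')+\mathcal O(\ell,\ell')$, where $\mathcal D$ is the contribution of the $\delta$ whose class lies in $H(\Q)$. These are the $\delta$ with $\delta_{13}=\delta_{23}=\delta_{31}=\delta_{32}=0$.

\section{The off-diagonal terms}

\begin{lemma}\label{off}
We have $\mathcal O(\ell,\ell')\ll p^{-1/2}\,\|T_\ell E\|_2\,\|T_{\ell'}E\|_2$.
\end{lemma}

\begin{proof}
We claim that every term which contributes to $\mathcal O(\ell,\ell')$ satisfies
\begin{equation}\label{saving}
\langle\delta\xi(h),\xi(h')\rangle\ll p^{-1/2}w(h)w(h').
\end{equation}
If $h$ or $h'$ has height $y>p^{5/4}$, then $w^2\le p^{-1/2}$ at that point, and \eqref{saving} follows from Lemma \ref{xi}.

Suppose that both heights are at most $p^{5/4}$. The matrices $\ell\delta$ and $\ell'\delta^{-1}$ are integral. By \eqref{entries}, the integers $\ell\delta_{13},\ell\delta_{23},\ell\delta_{31},\ell\delta_{32}$ are $O(L^{3/2}p^{5/8})=O(p^{7/8})$. They are not all zero, so the reduction of $\delta$ modulo $p$ is not in $\Hb$. Next, $t(\delta)=t(h'^{-1}\delta h)\in[1/2,2]$. Thus $\ell\ell't(\delta)$ is a positive integer not exceeding $8L^2<p$, and so $t(\delta)\not\equiv0\bmod p$. Now \eqref{saving} follows from Lemma \ref{xi} and Theorem \ref{finite} in the appendix.

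Insert \eqref{saving} in $\mathcal O(\ell,\ell')$, replace $\alpha$ by $|\alpha|$ in the definition of $\kappa$, and extend the sum to all $\delta$ by positivity. By the scalar version of \eqref{unfold}, the result is $p^{-1/2}\langle T_\ell E,T_{\ell'}E\rangle$.
\end{proof}

\section{The diagonal terms}

\begin{lemma}\label{diagonal}
We have $\mathcal D(\ell,\ell)\ll p^\epsilon$, and for $\ell\ne\ell'$,
\[
\mathcal D(\ell,\ell')\ll p^\epsilon L^{-1}\big(1+|\lambda_f(\ell)|\big)\big(1+|\lambda_f(\ell')|\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal C=r\,\Gamma_H\diag(n,1)\Gamma_H$, where $n\ge1$ and $r\in\Q^\times$ are prime to $p$. By \eqref{classical},
\[
\sum_{\delta\in\Gamma_H\backslash\mathcal C}\delta^{-1}\xi(\delta h)=\mu(\mathcal C)\,\xi(h),
\]
where $\mu(\mathcal C)$ is a Hecke eigenvalue of $\Psi$. We have $|\mu(\mathcal C)|=\sqrt n\,|\lambda_f(n)|$ for squarefree $n$, and $|\mu(\mathcal C)|\le|\Gamma_H\backslash\mathcal C|\ll n^{1+\epsilon}$ in all cases.

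Unfold the $h'$-integral below to $H(\R)$ and substitute $h'=\delta hu$. Since $|\det\delta|$ is constant on $\mathcal C$, the range of $u$ does not depend on $\delta$. Hence
\begin{align*}
&\int_X\int_X\sum_{\delta\in\mathcal C}\kappa(h'^{-1}\delta h)\langle\delta\xi(h),\xi(h')\rangle\,dh'\,dh\\
&\qquad=\int_X\int\kappa(u^{-1})\,\langle\xi(h),\mu(\mathcal C)\xi(hu)\rangle\,du\,dh\ \ll\ |\mu(\mathcal C)|\log p .
\end{align*}
Here we used that $\xi$ is bounded and that $\kappa$ has compact support on $H(\R)$.

It remains to list the double cosets. Suppose that $\diag(A,c)\in\Gamma\diag(\ell',1,1/\ell)\Gamma$. Comparing elementary divisors, we see that $|c|\in\{1,\ell',1/\ell,\ell'/\ell\}$, and that $|c|$ determines the double coset $\mathcal C$ of $A/c\in H(\Q)$. So there are at most four double cosets, and each has $n\mid\ell\ell'$. When $\ell=\ell'$, \eqref{mult} also contains $\mathcal C=\Gamma_H$ with weight $\ell^2+\ell+1$. Adding these contributions and dividing by $\ell\ell'$ gives the lemma.
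\end{proof}

\section{The choice of $L$}

By (D) we have $\sum_\ell|\lambda_\ell|^2\ll L$ and $\sum_\ell|\lambda_\ell|(1+|\lambda_f(\ell)|)\ll L$. We insert Lemmas \ref{off} and \ref{diagonal} in \eqref{cauchy} and apply Lemma \ref{period}. This gives
\begin{equation}\label{final}
\left|L\left(\tfrac12,\pi\times f\times\chi\right)\right|^2\ll p^{3+\epsilon}\Big(L^{-1}+p^{-1/2}\max_\ell\|T_\ell E\|_2^2\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The norm of $T_\ell$ is trivially at most $(\ell^2+\ell+1)/\ell\ll L$. So $\|T_\ell E\|_2^2\ll p^\epsilon L^3$ by Lemma \ref{majorant}. Take $L=p^{1/8}$ in \eqref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{better}]
On the functions of mean zero in $L^2(SL(3,\Z)\backslash SL(3,\R))$, the operator of averaging over $\Gamma\backslash M_\ell$ has norm $O(\ell^{-1/2+\epsilon})$ \cite{COU}. Thus $T_\ell$ has norm $O(\ell^{1/2+\epsilon})$ on that space. Splitting off the mean of $E$ and using Lemma \ref{majorant}, we get
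\[
\|T_\ell E\|_2\ll L\|E\|_1+L^{1/2+\epsilon}\|E\|_2\ll p^\epsilon L .
\]
Take $L=p^{1/6}$ in \eqref{final}.
\end{proof}

\appendix
\section{A matrix coefficient bound via Weil's estimate}

This appendix concerns finite groups only. Let $V$ be a unitary representation of $\Gb=PGL(3,\F_p)$ isomorphic to the permutation representation on flags, and let $\chi$ be a non-trivial character of $\F_p^\times$. Let $S\subset V$ be spanned by the $\Hb$-translates of a vector $\eta$ on which some Borel subgroup of $\Hb$ acts by $\chi\circ\det$.

\begin{theorem}\label{finite}
Let $\gamma\in\Gb\setminus\Hb$ with $t(\gamma)\ne0$. Then $\langle\gamma\xi,\xi'\rangle\ll p^{-1/2}$ for all unit vectors $\xi,\xi'\in S$. The implied constant is absolute.
\end{theorem}

We use Weil's bound for Kloosterman sums, and his bound in the following form (\cite{Weil}; see also \cite[Chapter 6]{Li}). Let $a_1,\dots,a_n\in\F_{p^2}$ be pairwise non-conjugate over $\F_p$. Let $\nu_i$ be a character of $\F_p(a_i)^\times$, extended by zero, and let $\psi_0$ be an additive character of $\F_p$. Unless all these characters are trivial,
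\begin{equation}\label{weil}
\sum_{x\in\F_p}\psi_0(x)\,\nu_1(x-a_1)\cdots\nu_n(x-a_n)\ll_n p^{1/2}.
\end{equation}

The hypothesis $\chi\ne1$ enters through the next lemma.

\begin{lemma}\label{fixed}
Let $\Pi$ be the orthogonal projection onto the vectors fixed by $u_{13}(\F_p)$, or onto those fixed by $u_{32}(\F_p)$. Then $\|\Pi\xi\|^2\le\|\xi\|^2/(p-1)$ for $\xi\in S$.
\end{lemma}

\begin{proof}
After translating $\eta$, we may assume that its Borel subgroup is the upper triangular group $B$. As a representation of $\Hb$, the space $S$ embeds in $(\chi\circ\det)\otimes\C[\mathbb P^1(\F_p)]$. So $\dim S\le p+1$ and $S=S_0\oplus S_1$. Here $B$ acts on $S_0\ni\eta$ by $\chi\circ\det$, and $S_1$ is either zero or $B$-irreducible of dimension $p-1$. Note that $\Pi$ commutes with $B$.

Consider $u_{13}$. We first show that $\Pi S_0=0$. The group $R=u_{12}(\F_p)u_{13}(\F_p)$ is the unipotent radical of a parabolic subgroup $RM$, and $a=\diag(s,1,1)$ is central in $M$. By the Bruhat decomposition, every $R$-orbit of flags contains an $M$-translate of a coordinate flag, and $a$ fixes such a flag. So $a$ preserves each $R$-orbit, and acts trivially on the $R$-fixed vectors of $V$. But $\Pi S_0$ is fixed by $R$, and $a$ acts on it by $\chi(s)$. Hence $\Pi S_0=0$.

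The group $U=u_{13}(\F_p)u_{23}(\F_p)$ is normalised by $\Hb$. The projection $\Pi_U$ onto its fixed vectors commutes with $\Hb$ and kills $\eta$, so it kills $S$. The $p+1$ subgroups of order $p$ in $U$ are conjugate under $\Hb$. Their projections add up to $1+p\Pi_U$, which is the identity on $S$. Therefore the compression of $\Pi$ to $S$ has trace $\dim S/(p+1)\le1$. It vanishes on $S_0$ and is a scalar on $S_1$, by Schur's lemma. This scalar is at most $1/(p-1)$, as required.

For $u_{32}$, repeat the argument with $R=u_{12}(\F_p)u_{32}(\F_p)$, $a=\diag(1,s,1)$ and $U=u_{31}(\F_p)u_{32}(\F_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We may multiply $\gamma$ by $\Hb$ on either side. Since $t=t(\gamma)\ne0$, the upper left $2\times2$ block of $\gamma$ is invertible. Multiplying on the left, we bring $\gamma$ to the form
\[
\begin{pmatrix}1_2&\mathbf b\\ \mathbf c&1+\mathbf{cb}\end{pmatrix},\qquad(\mathbf b,\mathbf c)\ne(0,0),\quad t=1+\mathbf{cb}.
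\]
Conjugation by $h\in\Hb$ replaces $(\mathbf b,\mathbf c)$ by $(h\mathbf b,\mathbf ch^{-1})$. This leaves three cases:
\begin{enumerate}
\item[(i)] $\gamma=u_{13}(1)$ or $\gamma=u_{32}(1)$;
\item[(ii)] $\gamma=u_{32}(1)u_{13}(1)$;
\item[(iii)] $\gamma=u_{32}(t-1)u_{23}(1)$, with $t\ne0,1$.
\end{enumerate}
The elements $z(s)=\diag(1,1,s)$ form the centre of $\Hb$, and act on $S$ by the character $\omega=\chi^{-2}$.

In case (i), write $\gamma=u(1)$. Conjugating by $z(s)$ shows that $\langle u(x)\xi,\xi'\rangle$ is the same for all $x\ne0$. It therefore equals $\langle(p\Pi-1)\xi,\xi'\rangle/(p-1)$, which is $O(1/p)$ by Lemma \ref{fixed}.

In cases (ii) and (iii), let $Q$ be the group generated by the $z(s)$ and the two root subgroups occurring in $\gamma$. Decompose $V$ orthogonally into irreducible representations $\rho$ of $Q$. By Lemma \ref{fixed}, those on which $u_{32}(\F_p)$ acts trivially contribute at most $1/(p-1)$ in total to $|\langle\gamma\xi,\xi'\rangle|$. The components of $\xi$ and $\xi'$ are again $\omega$-eigenvectors of $z$. So it suffices to prove, for each remaining $\rho$, that
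\begin{equation}\label{goal}
\langle\gamma\zeta,\zeta'\rangle\ll p^{-1/2}\quad\text{for all unit $\omega$-eigenvectors }\zeta,\zeta'\in\rho .
\end{equation}

\smallskip
\emph{Case (ii).} We have $u_{13}(x)u_{32}(y)=u_{32}(y)u_{13}(x)u_{12}(xy)$. The group $u_{12}(\F_p)$ is central in $Q$, so it acts on $\rho$ by a character $\psi_0$.

Suppose that $\psi_0=1$. Choose a unit vector $v$ on which $u_{13}(x)u_{32}(y)$ acts by $e^{2\pi i(mx+ny)/p}$ with $n\ne0$. The vectors $z(s)v$ form an orthonormal basis of $\rho$, and $\gamma$ multiplies $z(s)v$ by $e^{2\pi i(ms+n\bar s)/p}$. Both $\zeta$ and $\zeta'$ are multiples of $\sum_s\bar\omega(s)z(s)v$. So $(p-1)|\langle\gamma\zeta,\zeta'\rangle|$ is the modulus of the Kloosterman sum $\sum_se^{2\pi i(ms+n\bar s)/p}$, and \eqref{goal} holds.

Suppose that $\psi_0\ne1$. Then $u_{32}(\F_p)$ permutes the $p$ eigenspaces of $u_{13}(\F_p)$ transitively. So there is a unit vector $v_0$ fixed by $u_{13}(\F_p)$, and we may take it to be an eigenvector of $z$, with character $\nu$ say. The vectors $v_y=u_{32}(y)v_0$ satisfy
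\[
u_{13}(x)v_y=\psi_0(xy)v_y,\qquad z(s)v_y=\nu(s)v_{sy},\qquad\gamma v_y=\psi_0(y)v_{y+1},
\]
and form an orthonormal basis of $\rho$. For $y\ne0$ the coordinates of $\zeta$ and $\zeta'$ are $c\beta(y)$ and $c'\beta(y)$, where $\beta=\nu\bar\omega$ and $c,c'\ll p^{-1/2}$. Separating the terms $y=0,-1$, we get
\[
\langle\gamma\zeta,\zeta'\rangle=c\overline{c'}\sum_y\psi_0(y)\beta(y)\bar\beta(y+1)+O(p^{-1/2}).
\]
Now \eqref{goal} follows from \eqref{weil}.

\smallskip
\emph{Case (iii).} Here $Q$ is the lower right block $GL(2,\F_p)$, $\dim\rho>1$, and
\[
\gamma=\begin{pmatrix}1&1\\t-1&t\end{pmatrix},\qquad z(s)=\begin{pmatrix}1&0\\0&s\end{pmatrix}.
\]
The representation $\rho$ either lies in a principal series or is cuspidal \cite[\S5.2]{FH}.

A principal series consists of the functions $\zeta$ on $\F_p^2\setminus\{0\}$ which are homogeneous for a given character. The action is $(g\zeta)(\mathbf x)=\nu(\det g)\zeta(\mathbf xg)$ for a character $\nu$, and the inner product is a sum over $\mathbb P^1(\F_p)$. Off the two axes, $\zeta$ and $\zeta'$ equal $c\beta_1(x_1)\beta_2(x_2)$ and $c'\beta_1(x_1)\beta_2(x_2)$, with characters $\beta_1,\beta_2$ and constants $c,c'\ll p^{-1/2}$. No entry of $\gamma$ vanishes, so $\mathbf x$ and $\mathbf x\gamma$ are never both on an axis. Hence
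\[
\langle\gamma\zeta,\zeta'\rangle=c\overline{c'}\sum_y\beta_1(1+(t-1)y)\,\beta_2(1+ty)\,\bar\beta_2(y)+O(p^{-1/2}).
\]
The three linear factors have distinct roots, so \eqref{weil} gives \eqref{goal} unless $\beta_1=\beta_2=1$. In that case $\rho$ consists of the functions on $\mathbb P^1(\F_p)$ with sum zero. This forces $c,c'\ll1/p$, and the trivial bound is enough.

A cuspidal $\rho$ has dimension $p-1$. It is attached to a character $\theta\ne\theta^p$ of $\F_{p^2}^\times$, and for non-scalar $g$,
\[
\tr\rho(g)=-\sum_{\substack{\lambda\in\F_{p^2}^\times\\ \Tr\lambda=\tr g,\ \Nm\lambda=\det g}}\theta(\lambda).
\]
In particular $\tr\rho(z(s))=0$ for $s\ne1$. So the $\omega$-eigenspace is a line, and we may take $\zeta'=\zeta$. The matrix $\gamma z(s)$ has trace $1+ts$ and determinant $s$. The equation $\Tr\lambda=1+t\Nm\lambda$ is equivalent to $\Nm(t\lambda-1)=1-t$. With the non-trivial character $\theta_1=\theta\cdot(\bar\omega\circ\Nm)$, we obtain
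\begin{equation}\label{circle}
\langle\gamma\zeta,\zeta\rangle=\frac1{p-1}\sum_{s\ne0}\bar\omega(s)\tr\rho(\gamma z(s))=\frac{-1}{p-1}\sum_{\Nm(t\lambda-1)=1-t}\theta_1(\lambda).
\end{equation}
This resembles the Soto-Andrade sums estimated in \cite{Katz,Li}. To bound it, fix $c\in\F_{p^2}$ of norm $1-t$ and $a\in\F_{p^2}\setminus\F_p$. Since $t\ne0,1$, we have $c\ne0,-1$, and $\lambda=0$ does not occur in \eqref{circle}. All but one of the $\lambda$ which do occur are given by
\[
t\lambda=1+c\,\frac{x-a^p}{x-a}=(1+c)\,\frac{x-a'}{x-a},\qquad x\in\F_p,\quad a'=\frac{a+ca^p}{1+c}.
\]
Here $a'\ne a,a^p$, and $a'\notin\F_p$ because $\lambda\ne0$. So \eqref{weil} applies to $\sum_x\theta_1(x-a')\bar\theta_1(x-a)$, and \eqref{goal} follows.
\end{proof}

\end{document}
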